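\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\z}{{\bf z}}
\newcommand{\q}{{\bf q}}
\newcommand{\cc}{{\bf c}}
\newcommand{\rr}{{\bf r}}
\newcommand{\X}{{\bf X}}
\newcommand{\one}{{\bf 1}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eb}{E_{\rm b}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\ee}{{\mathfrak e}}
\newcommand{\kk}{{\mathsf k}}
\newcommand{\Da}{\nabla^\al}
\newcommand{\en}[1]{\|#1\|_{\rm E}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[A Dilute Gas of Fermion Pairs]{Gross-Pitaevskii Dynamics and Equation of State of a Dilute Gas of Fermion Pairs}
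\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81V70, 35Q55, 82B10}

\begin{abstract}
We study spin-$\frac12$ Fermions whose short-range interaction binds pairs and favors no larger cluster. Starting from the many-Fermion Schr\"odinger equation, we prove that a condensate of $N$ pairs, spread over a length of order $N$, remains a condensate and evolves by the Gross-Pitaevskii equation. The coupling constant is $4\pi a$, where $a$ is the pair-pair scattering length of the four-body problem. We also prove that in the thermodynamic limit the ground state energy density at small pair density $\rho$ is $-\Eb\rho+2\pi a\rho^2+o(\rho^2)$, with $\Eb$ the binding energy. Our hypothesis holds for every bounded, radial, finite-range binding potential, provided equal spins repel each other sufficiently.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Cold Fermionic atoms can be bound into diatomic molecules, and these molecules have been seen to form a Bose-Einstein condensate \cite{GRJ}. Such experiments are interpreted by treating each molecule as a point Boson and using the Gross-Pitaevskii (GP) equation, with a scattering length computed from the collision of two molecules \cite{PSS}. The Schr\"odinger equation of the system contains no Bosons, however. Its wave function is antisymmetric, and colliding molecules can be deformed or can trade partners. In this paper we derive the time-dependent GP equation, and the low density equation of state, from that Schr\"odinger equation.

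The earlier rigorous work on these two problems starts from an approximate theory. Hainzl and Seiringer \cite{HS} obtained the GP energy from the BCS functional (see also \cite{CC}), Br\"aunlich, Hainzl and Seiringer \cite{BHS} included the direct and exchange terms, and Hainzl and Schlein \cite{HSch} obtained the time-dependent GP equation from time-dependent BCS theory. These theories admit only quasi-free states, and their coupling constants do not come from the four-body problem, as is noted in \cite{HS}. For point Bosons the energy formula is due to Dyson \cite{D} and to Lieb and Yngvason \cite{LY}, and the GP dynamics to Erd\H os, Schlein and Yau \cite{ESY2}; see also \cite{P,BOS}. Repulsive Fermions, which form no molecules, were treated in \cite{LSS}. Our localization of the energy is in the spirit of the proof of Bose-Einstein condensation by Lieb and Seiringer \cite{LS}.

Let $\x_1,\dots,\x_{n_\uparrow}$ and $\y_1,\dots,\y_{n_\downarrow}$ in $\R^3$ be the positions of the particles of spin up and down. The Hamiltonian
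\begin{equation}
H=-\sum_i\Delta_{\x_i}-\sum_j\Delta_{\y_j}+\sum_{i,j}v(\x_i-\y_j)+V_\parallel\ ,
\end{equation}
with $V_\parallel=\sum_{i<j}v_\parallel(\x_i-\x_j)+\sum_{i<j}v_\parallel(\y_i-\y_j)$, acts on functions that are antisymmetric in the $\x$'s and in the $\y$'s. For $n_\uparrow=n_\downarrow=n$ we call this space $\HH_n$. Both potentials are real, bounded, radial and of finite range. We assume that $-2\Delta+v$ has a ground state $\al>0$, $\|\al\|=1$, of energy $-\Eb<0$, and we put
\begin{equation}
K=H+\half\Eb(n_\uparrow+n_\downarrow)\ .
\end{equation}
We write $K(\Psi',\Psi)$ for the form of $K$, and $K(\Psi)=K(\Psi,\Psi)$.

If $K$ had negative spectrum for some particle numbers, a dilute gas would gain energy by forming clusters other than pairs, and Theorem \ref{T2} below would be false. We assume that $K\geq0$, with some room to spare. Let $P_s$ be the number of pairs of particles of {\it equal} spin at distance at most $s$.

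\medskip\noindent
{\bf (S)} {\it For every $s>0$ there is a $\delta>0$ such that $K\geq\delta P_s$ for all $n_\uparrow,n_\downarrow$.}

\medskip\noindent
In words, $K\geq 0$ survives small finite-range changes of $v_\parallel$. Conditions of this kind were used for Coulomb matter in \cite{F,CLY}. Here the condition can be verified.

\begin{prop}\label{P1}
For every $v$ as above there are constants $C_*,R_*$ such that {\rm (S)} holds whenever $v_\parallel(\x)\geq C_*\one(|\x|\leq R_*)$ for all $\x$.
\end{prop}

To define the scattering length take four particles, with $\rr_i=\x_i-\y_i$ and $\cc_i=\half(\x_i+\y_i)$ for $i=0,1$. Remove the center of mass $\z=\half(\cc_0+\cc_1)$, and let $\q=\cc_0-\cc_1$ and $\xi=(\q,\rr_0,\rr_1)\in\R^9$. Then $K$ becomes
\begin{equation}
\kk=-\Delta_\q+\sum_{i=0,1}\big(-2\Delta_{\rr_i}+v(\rr_i)+\Eb\big)+I\ ,
\end{equation}
where $I$ is the sum of the four interactions between the two pairs. Let $\al_i=\al(\rr_i)$, let $\tau$ exchange $\y_0$ and $\y_1$, and let $h_\infty=(1-\tau)\al_0\al_1$. The function $\kk h_\infty=(1-\tau)I\al_0\al_1$ decays exponentially on $\R^9$. The {\it pair-pair scattering length} $a$ is defined by
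\begin{equation}\label{defa}
8\pi a=\inf_g\,\langle h_\infty-g,\kk(h_\infty-g)\rangle\ ,
\end{equation}
where $g\in C_c^\infty(\R^9)$ is antisymmetric in the $\x$'s and in the $\y$'s. This is the usual variational principle, with $4\pi a$ coming from each of the two ways of forming pairs. We shall show that (S) implies $0<a<\infty$.

Condensation of pairs is expressed through the two-body density matrix \cite{Y}. For $\chi\in L^2(\R^6)$ define $b(\chi):\HH_{n+1}\to\HH_n$ by
\begin{equation}
(b(\chi)\Psi)(\X)=(n+1)\int\overline{\chi(\x_0,\y_0)}\,\Psi(\x_0,\y_0,\X)\,d\x_0d\y_0\ ,
\end{equation}
where $\X$ collects the other $2n$ positions. The pair density matrix $\gamma$ of a unit vector $\Psi\in\HH_N$ is given by $\langle\chi,\gamma\chi\rangle=\|b(\chi)\Psi\|^2$. It satisfies $0\leq\gamma\leq N$, and complete condensation means that this bound is asymptotically attained. For $f\in L^2(\R^3)$ we set
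\begin{equation}
f_N(\cc)=N^{-3/2}f(\cc/N)\ ,\qquad \chi_f(\x,\y)=f_N\big(\half(\x+\y)\big)\al(\x-\y)\ .
\end{equation}
A cloud of size $N$ is the GP regime: the kinetic and interaction energies of a pair are both of order $N^{-2}$. Hence $K$ is of order $1/N$, and the natural unit of time is $N^2$.

\begin{thm}[{\bf GP Dynamics of Fermion Pairs}]\label{T1}
Assume {\rm (S)}. Let $\phi_0\in H^1(\R^3)$ with $\|\phi_0\|=1$, and let $\Psi\in\HH_N$ be a sequence of unit vectors with
\begin{equation}\label{hyp}
\sup_N NK(\Psi)<\infty\ ,\qquad \lim_{N\to\infty}\frac1N\langle\chi_{\phi_0},\gamma\chi_{\phi_0}\rangle=1\ .
\end{equation}
Let $\gamma_t$ be the pair density matrix of $\Psi_t=e^{-iN^2tH}\Psi$, and let $\phi_t$ solve
\begin{equation}\label{GP}
i\partial_t\phi_t=-\half\Delta\phi_t+4\pi a|\phi_t|^2\phi_t\ .
\end{equation}
Then, for every $t\in\R$,
\begin{equation}\label{concl}
\lim_{N\to\infty}\Big\|\frac1N\gamma_t-|\chi_{\phi_t}\rangle\langle\chi_{\phi_t}|\Big\|=0
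\end{equation}
in operator norm. Moreover, the expectation of $\NN[h]=N^{-1}\sum_ih(\x_i/N)$ in $\Psi_t$ tends to $\int h|\phi_t|^2$ for every $h\in C_c^\infty(\R^3)$.
\end{thm}

\begin{rem}
States satisfying (\ref{hyp}) exist for every $\phi_0$; see Lemma \ref{Ltrial}. Their energy need only be bounded, so they need not contain the correct four-body correlations. Trace norm convergence is impossible, since $\gamma_t/N$ has trace $N$.
\end{rem}

For the second result let $e(\rho)$ be the ground state energy per unit volume of $H$ on $\HH_n$ in a Dirichlet cube, in the limit of infinite volume with $n/{\rm volume}\to\rho$. (Our bounds hold for the upper and the lower limit alike.)

\begin{thm}[{\bf Equation of State}]\label{T2}
Assume {\rm (S)}. Then, as $\rho\to0$,
\begin{equation}
e(\rho)=-\Eb\rho+2\pi a\rho^2+o(\rho^2)\ .
\end{equation}
\end{thm}

We need one substantial result from the literature. It was proved in \cite{ESY1}, and again, for mixtures of product states as here, in \cite{CHPS}.

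\begin{thm}[{\bf Uniqueness for the GP Hierarchy}]\label{T3}
Let $\mu_t$, $|t|\leq T$, be probability measures on the unit ball of $L^2(\R^3)$, all supported in one bounded subset of $H^1(\R^3)$. Suppose that the operators $\gamma^{(k)}_t=\int|u^{\otimes k}\rangle\langle u^{\otimes k}|d\mu_t(u)$ are weakly continuous in $t$ and satisfy, for all $k\geq1$,
\begin{equation}\label{hier}
\gamma_t^{(k)}={\mathcal U}_t\gamma_0^{(k)}-4\pi ia\sum_{j=1}^k\int_0^t{\mathcal U}_{t-s}{\rm Tr}_{k+1}\big[\delta(\x_j-\x_{k+1}),\gamma_s^{(k+1)}\big]ds\ ,
\end{equation}
where ${\mathcal U}_t$ is conjugation by $\exp(\frac{it}2\sum_j\Delta_j)$. If $\gamma_0^{(k)}=|\phi_0^{\otimes k}\rangle\langle\phi_0^{\otimes k}|$ for all $k$, then $\gamma_t^{(k)}=|\phi_t^{\otimes k}\rangle\langle\phi_t^{\otimes k}|$ for all $k$ and $|t|\leq T$.
\end{thm}

Let us explain the strategy. Lieb and Seiringer freeze all particles but one and divide by the expected one-body function. They show that the gradient of the quotient is small except in little balls around the frozen particles, where the interaction energy resides, and then use a Poincar\'e inequality that tolerates these holes. We freeze all particles but {\it two} and divide by $\al$. Lemma \ref{Lloc} localizes the energy: the small quantity $K$ controls the gradient of the quotient away from the frozen particles, as well as the energy in the holes. Lemmas \ref{Lone} and \ref{Lcoll} are loosely analogous to their Poincar\'e inequality. The second of these shows that a collision acts only through the mean value of the quotient on a surrounding shell.

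With this information we compute, in Lemma \ref{Lmain}, the commutator of $K$ with an operator that removes one pair. The four-body correlations are built into that operator, so nothing has to be known about the state except its energy. This is in the spirit of the oscillating test functions of \cite{CM} and of the corrected counting functional of \cite{P}. The commutator yields the equation of motion in Theorem \ref{T1} and the chemical potential in Theorem \ref{T2}.

\section{The Proofs}

The letters $c,C$ denote positive constants, and $\langle F\rangle_\Psi=\int F|\Psi|^2$. Let $R_0$ be the range of $v$. The function $\al$ is radial and $C^1$, and for $|\rr|>R_0$ it is a multiple of $|\rr|^{-1}\exp(-\sqrt{\Eb/2}\,|\rr|)$. In particular $\nabla\al/\al$ is bounded. We write $\Da f=\al\nabla(f/\al)$ and, with $B_s$ the ball of radius $s$,
\begin{equation}
{\mathcal F}_s(f)=\int_{B_s}\big(2|\nabla f|^2+(v+\Eb)|f|^2\big)\ .
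\end{equation}

\begin{lem}[{\bf Poincar\'e Inequality for One Pair}]\label{Lone}
There is an $s_0\geq2R_0$ such that for $s_0\leq s\leq\infty$ and $f\in H^1(B_s)$, with $f^\perp$ the part of $f$ orthogonal to $\al$ in $L^2(B_s)$,
\begin{gather}
c\|f^\perp\|_{H^1(B_s)}^2\leq\int_{B_s}|\Da f|^2\leq C\|f^\perp\|^2_{H^1(B_s)}\ ,\label{one1}\\
c\int_{B_s}|\Da f|^2-Ce^{-cs}\int_{B_s}|f|^2\leq{\mathcal F}_s(f)\leq2\int_{B_s}|\Da f|^2\ .\label{one2}
\end{gather}
\end{lem}

\begin{proof}
Partial integration gives ${\mathcal F}_s(f)=2\int_{B_s}|\Da f|^2+2\int_{\partial B_s}(\al'/\al)|f|^2$, and $\al'(s)<0$. Since also $\Da f=\Da f^\perp$, both upper bounds follow.

Take $j_1^2+j_2^2=1$ with $j_1=1$ on $B_{s/2}$, $j_1=0$ outside $B_s$ and $|\nabla j_i|\leq C/s$. The overlap of $j_1f^\perp$ with $\al$ is at most $Ce^{-cs}\|f^\perp\|$, and $v$ vanishes on the support of $j_2$. The IMS formula and the spectral gap of $-2\Delta+v$ give ${\mathcal F}_s(f^\perp)\geq c\|f^\perp\|^2$ for large $s$. As $v$ is bounded, ${\mathcal F}_s(f^\perp)\geq c\|f^\perp\|^2_{H^1}$. This proves (\ref{one1}). For any $g$ the mixed term ${\mathcal F}_s(\al,g)=2\al'(s)\int_{\partial B_s}g$ is bounded by $Ce^{-cs}\|g\|_{H^1(B_s)}$. Writing $f$ as $f^\perp$ plus a multiple of $\al$, we obtain (\ref{one2}).
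\end{proof}

We next say which particles of a configuration count as paired. Fix $R\geq\max\{4,2s_0\}$. A {\it couple} is any $(\x_i,\y_j)$. It has a center $\cc$ and a relative coordinate $\rr$, and we let $D$ be the distance from $\cc$ to the nearest of the other particles. Put
\begin{equation}
D^0=\max\{R,2|\rr|\}\ ,\qquad\kappa=\min\{1,(D-D^0+1)_+\}\ .
\end{equation}
The couple is a {\it dimer} if $D>D^0$. A particle that is in no dimer is {\it loose}. If $\kappa>0$, then $D-|\rr|/2>\frac34D^0-1\geq|\rr|$, so the two particles are each other's unique nearest neighbors. Hence couples with $\kappa>0$ are disjoint. Define
\begin{equation}
\ee(\Psi)=\sum_{\rm dimers}\big(|\nabla_\cc\Psi|^2+|\Da_\rr\Psi|^2\big)+\sum_{p\ {\rm loose}}\big(|\nabla_p\Psi|^2+|\Psi|^2\big)\ ,\qquad\DD(\Psi)=\int\ee(\Psi)\ .
\end{equation}
If $\ee_p$ is the summand that contains the particle $p$, then
\begin{equation}\label{gradp}
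|\nabla_p\Psi|^2\leq C\big(\ee_p(\Psi)+|\Psi|^2\big)\ .
\end{equation}
Let $M_s$ be the number of particles that are not in a dimer with $D>s$, and $\nu_s$ the number that are not in a dimer with $|\rr|<s$. A particle with a neighbor of equal spin within distance $s$ is counted in $M_{2s}$.

\begin{lem}[{\bf Localization of the Energy}]\label{Lloc}
One can choose $R$, $c$ and $C_1$, depending only on $v$, such that for all particle numbers and all $s\geq1$
\begin{gather}
K(\Psi)\geq c\DD(\Psi)+\langle V_\parallel-C_1P_{6R}\rangle_\Psi\ ,\label{gard}\\
\sum_{\rm couples}\int|\nabla_\cc(\kappa\Psi)|^2\leq C\DD(\Psi)\ ,\qquad\langle M_s\rangle_\Psi\leq Cs^3\DD(\Psi)\ ,\label{dys}\\
\langle\nu_s\rangle_\Psi\leq C\DD(\Psi)+C(n_\uparrow+n_\downarrow)e^{-cs}\|\Psi\|^2\ .\label{tail}
\end{gather}
If {\rm (S)} holds, then $\DD\leq CK$, uniformly in the particle numbers. On $\HH_2$ we also have $K\leq C\DD$.
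\end{lem}

\begin{proof}
If $\kappa>0$ and the couple is not a dimer, both of its particles are loose. Since $|\nabla_\cc\kappa|\leq1$, the first bound in (\ref{dys}) follows. For the second we argue as in Dyson's lemma \cite{D,LY}. Fix $\rr$ and the other particles. The function $F(\cc)=\kappa\Psi$ vanishes within distance $1$ of each of them. Along a ray from such a particle, inside its Voronoi cell, Schwarz's inequality gives $|F(t)|^2\leq\int_1^t|F'(t')|^2t'^2dt'$. Therefore $\int_{D\leq s}|F|^2\leq\frac13s^3\int|\nabla F|^2$, and we sum over the couples. The constants in (\ref{dys}) do not depend on $R$.

For fixed $\cc$ and fixed other particles, a couple is a dimer exactly when $D>R$ and $\rr\in B_{D/2}$. Applying (\ref{one1}) on this ball, and using the decay of $\al$, we get (\ref{tail}). Moreover,
\begin{multline}\label{split}
K(\Psi)=\sum_{\rm couples}\int_{D>R}\Big({\mathcal F}_{D/2}(\Psi)+\half\int_{B_{D/2}}|\nabla_\cc\Psi|^2d\rr\Big)\\
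+\int\sum_{p\ {\rm loose}}\big(|\nabla_p\Psi|^2+\half\Eb|\Psi|^2\big)+\langle V_\parallel+V'\rangle_\Psi\ ,
\end{multline}
where $V'$ is the sum of $v(\rr)$ over the couples that are not dimers. By (\ref{one2}), the terms before $\langle V_\parallel+V'\rangle_\Psi$ add up to at least
\begin{equation}
c\DD(\Psi)-C\sum_{m\geq R-1}e^{-cm}\langle M_{m+1}\rangle_\Psi\ .
\end{equation}
By (\ref{dys}) this is at least $\frac c2\DD(\Psi)$ if $R$ is large.

It remains to show that $|V'|\leq C_1P_{6R}$. A couple contributing to $V'$ has $|\rr|\leq R_0$, hence $D\leq R$. Tile space with cubes $Q$ of side $R$, and let $n_Q$ be the number of particles within distance $2R$ of $Q$. At most $n_Q^2$ contributing couples have $\x_i\in Q$, and there are none unless $n_Q\geq3$. In that case the $n_Q$ particles contain at least $n_Q^2/16$ pairs counted in $P_{6R}$. Each such pair occurs for a bounded number of cubes, and (\ref{gard}) is proved.

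Since $|V_\parallel|+|V'|\leq CP_s$ for some $s$, condition (S) and (\ref{gard}) imply $\DD\leq CK$. On $\HH_2$ we have $P_s\leq M_{2s}$, so $K\leq C\DD$ follows from (\ref{split}), (\ref{one2}) and (\ref{dys}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Take $R_*=6R$ and $C_*=C_1+1$, so that $K\geq c\DD+P_{6R}$. Let $n'_Q$ be the number of particles of a given spin in the cube $Q$ that have a neighbor of equal spin within distance $s$. Summing over cubes and both spins,
\[
P_s\leq C_s\sum (n'_Q)^2\leq C_s(2P_{6R}+M_{2s})\ .
\]
Now (S) follows from (\ref{dys}).
\end{proof}

From here on (S) is assumed. We put $\ell=(\ln N)^2$, so that $e^{-c\ell}=O(N^{-\infty})$, meaning smaller than any power of $1/N$. Let $\zeta(\rr)$ be a smooth cutoff on the scale $\ell$, equal to $1$ on $B_{\ell/2}$ and supported in $B_\ell$. Let $\theta(t)$ be $0$ for $t\leq10\ell$, $1$ for $t\geq11\ell$, and linear in between.

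We turn to the four-body problem. We use the norm $|\xi|^2=|\q|^2+\half|\rr_0|^2+\half|\rr_1|^2$. It is the sum of the squared distances of the four particles from $\z$, and so is permutation invariant. A function $g$ on $\R^9$ is regarded as a translation invariant function of four particles, with $\DD(g)=\int\ee(g)d\xi$. Multiplying by a function of $\z$ that spreads out to infinity, we see from Lemma \ref{Lloc} that for antisymmetric $g\in H^1(\R^9)$ and $s\geq 1$
\begin{equation}\label{four}
c\DD(g)\leq\kk(g)\leq C\DD(g)\ ,\qquad\int_{|\xi|\leq s}|g|^2\leq Cs^3\kk(g)\ .
\end{equation}
Thus $|\langle\kk h_\infty,g\rangle|\leq C\kk(g)^{1/2}$. The functional in (\ref{defa}) equals $\langle h_\infty,\kk h_\infty\rangle-2\,{\rm Re}\langle\kk h_\infty,g\rangle+\kk(g)$. Hence $a$ is finite, and $\kk(g)\leq C$ for almost minimizers.

Given $0<\eta\leq1$, choose a real antisymmetric $w\in C_c^\infty(\R^9)$ such that $g=2w$ comes within $\eta^2$ of the infimum. The function
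\begin{equation}
Y=I\al_0\al_1-\kk w
\end{equation}
is bounded, decays exponentially, and satisfies $(1-\tau)Y=\kk(h_\infty-2w)$. Varying $2w$ in the direction of an antisymmetric $g$ cannot lower the functional by more than $\eta^2$. This gives the first of the relations
\begin{equation}\label{Y}
|\langle Y,g\rangle|\leq\eta\,\kk(g)^{1/2}\ ,\qquad|\langle Y,h_\infty\rangle-4\pi a|\leq C\eta\ .
\end{equation}
The second follows on writing $h_\infty=(h_\infty-2w)+2w$. Constants $C$ never depend on $\eta$, whereas the terms $O(\cdot)$ and $o(1)$, which refer to $N\to\infty$, may.

The following trial state, of Dyson-Jastrow type, supplies initial data for Theorem \ref{T1} and the upper bound in Theorem \ref{T2}.

\begin{lem}[{\bf Trial States}]\label{Ltrial}
Let $\phi\in C_c^\infty(\R^3)$, $\|\phi\|=1$. There are unit vectors $\Psi\in\HH_N$, with all particles within distance $\ell$ of the support of $\phi_N$, such that $\langle\chi_\phi,\gamma\chi_\phi\rangle/N\to1$ and
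\begin{equation}\label{trial}
\limsup_{N\to\infty}NK(\Psi)\leq\int|\nabla\phi|^2+(2\pi a+\eta^2)\int|\phi|^4\ .
\end{equation}
Furthermore, $a>0$.
\end{lem}

\begin{proof}
Let $d_1\leq d_2$ be the two smallest of the distances $|\x_i-\x_j|$, $i<j$. Write $\tilde\al_k=(\zeta\al)(\x_k-\y_k)$, and let $w_{ij}$ be $w$ evaluated on the couples $(\x_i,\y_i)$ and $(\x_j,\y_j)$. Let $W$ be $(N!)^{-1/2}$ times the signed sum, over all permutations of the $\y$'s, of
\[
\prod_k\tilde\al_k-\sum_{i<j}w_{ij}\prod_{k\neq i,j}\tilde\al_k\ .
\]
We take $\Psi=\Phi W$ with $\Phi=\theta(d_2)\prod_i\phi_N(\x_i)$, and normalize at the end. As $W$ is real,
\begin{equation}\label{ims}
K(\Psi)=\int|\nabla\Phi|^2W^2+\int|\Phi|^2\,W\,KW\ .
\end{equation}

Fix the $\x$'s with $d_2>10\ell$, and let $\x$ be the difference of the two closest ones. Then $\sqrt{N!}\,W$ is a sum of $N!/2$ terms with disjoint supports in the $\y$'s. Each is a product of the four-body function $h=(1-\tau)\tilde\al_0\tilde\al_1-2w$ and $N-2$ factors $\tilde\al$, and different factors do not interact. Up to $O(N^{-\infty})$, the $\y$-integrals of $W^2$ and $W\,KW$ are therefore
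\[
{\mathsf n}(\x)=\half\int h^2\,d\y_0d\y_1\qquad\text{and}\qquad{\mathsf v}(\x)=\half\int h\,\kk h\,d\y_0d\y_1\ .
\]
Both are bounded uniformly in $N$. For $|\x|>3\ell$ they equal $1$ and $0$ up to $O(N^{-\infty})$, and $\int_{|\x|\leq3\ell}{\mathsf v}\leq4\pi a+\eta^2+o(1)$.

For independent points of density $|\phi_N|^2$, the expected number of pairs within distance $11\ell$ is $O(\ell^3/N)$. The expected number of choices of two such pairs is $O(\ell^6/N^2)$. The same bounds hold if one density is replaced by $N^2|\nabla\phi_N|^2$. It follows that $\|\Psi\|\to1$, that the first term in (\ref{ims}) is $N^{-1}\int|\nabla\phi|^2+o(1/N)$, and that the second is $(2N)^{-1}\int|\phi|^4\int_{|\x|\leq3\ell}{\mathsf v}+o(1/N)$. This proves (\ref{trial}).

Up to $o(1)$ in norm, $\Psi$ equals $\Psi^{(N)}$, where
\[
\Psi^{(n)}=(n!)^{-1/2}\,\one(d_1>11\ell)\prod_{i=1}^n\phi_N(\x_i)\,\det\big[(\zeta\al)(\x_i-\y_j)\big]\ .
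\]
If the first couple has $|\rr|<\ell$, the first column of the determinant has at most one nonzero entry. Hence $N^{-1/2}\langle\Psi^{(N-1)},b(\chi_\phi)\Psi^{(N)}\rangle\to1$, which gives the condensation.

Finally, in the state $\Psi$ the event $3\ell<d_1<6\ell$ has probability at least $c\ell^3N^{-1}\int|\phi|^4$ for large $N$, and it implies $M_{12\ell}\geq1$. By Lemma \ref{Lloc}, the right side of (\ref{trial}) is thus at least $c\int|\phi|^4$, with $c$ independent of $\phi$ and $\eta$. By scaling, $\int|\nabla\phi|^2/\int|\phi|^4$ can be made arbitrarily small. Hence $2\pi a\geq c$.
\end{proof}

A diagonal argument now gives states satisfying (\ref{hyp}) for every $\phi_0\in H^1$.

Let $U_0$ be the characteristic function of the shell $20\ell<|\x|<21\ell$, divided by its volume, and let $\XX_0=\{|\rr_0|,|\rr_1|<\ell,\ |\q|<22\ell\}\subset\R^9$. For a function $h$ on $\R^9$ define
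\begin{equation}
m(h)=\int_{\XX_0}U_0(\cc_0-\x_1)\al_0\al_1h\,d\xi\ ,\quad
Q(h)=\int_{|\xi|\leq25\ell}\big(\ee(h)+(\ell^{-3}+\nu_\ell)|h|^2\big)d\xi\ .
\end{equation}

\begin{lem}[{\bf Poincar\'e Inequality for a Collision}]\label{Lcoll}
For antisymmetric $h\in H^1_{\rm loc}(\R^9)$,
\begin{equation}
\Big|\int_{\XX_0}Yh\,d\xi-4\pi a\,m(h)\Big|\leq(C\eta+o(1))\,Q(h)^{1/2}\ .
\end{equation}
\end{lem}

\begin{proof}
Write $m=m(h)$ and $Q=Q(h)$. Schwarz's inequality gives $|m|^2\leq CQ$. On ${\mathcal Z}=\XX_0\cap\{|\q|>19\ell\}$ both couples are dimers. We apply (\ref{one1}) in $\rr_0$ and $\rr_1$, and the usual Poincar\'e inequality in $\q$. This shows that $h$ lies within $C\ell Q^{1/2}$, in $L^2({\mathcal Z})$, of a multiple of $\al_0\al_1$. The functional $m(\cdot)$ has norm at most $C\ell^{-3/2}$ on $L^2({\mathcal Z})$, and $m(\al_0\al_1)=1-O(N^{-\infty})$. So the multiple can be taken to be $m$.

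Consider the shell $\Sigma=\{20\ell\leq|\xi|\leq21\ell\}$. On $\Sigma\setminus{\mathcal Z}$ the function $\al_0\al_1$ is $O(N^{-\infty})$, and on $\Sigma\setminus({\mathcal Z}\cup\tau{\mathcal Z})$ we have $\nu_\ell\geq1$. Using antisymmetry on $\tau{\mathcal Z}$, we conclude that
\begin{equation}
\int_\Sigma|h-mh_\infty|^2\leq C\ell^2Q\ .
\end{equation}
Next, $\DD(h_\infty)<\infty$. Indeed, $\ee(\al_0\al_1)$ vanishes when both couples are dimers, and otherwise it is at most $C\al_0^2\al_1^2$ and $|\q|\leq R+3|\rr_0|+3|\rr_1|$.

Let $j(|\xi|)$ fall linearly from $1$ to $0$ across $\Sigma$, and let $g=j\,(h-mh_\infty)$. This function is antisymmetric, and by (\ref{four})
\[
\kk(g)\leq C\DD(g)\leq C\Big(Q+|m|^2\DD(h_\infty)+\ell^{-2}\int_\Sigma|h-mh_\infty|^2\Big)\leq CQ\ .
\]
By the decay of $Y$, we have $\int_{\XX_0}Yh=\langle Y,g\rangle+m\langle Y,h_\infty\rangle+O(N^{-\infty})Q^{1/2}$. Now use (\ref{Y}).
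\end{proof}

We return to the many-body problem, on spaces $\HH_n$ with $n-N$ bounded. Put
\begin{equation}
\en{\Psi}^2=\|\Psi\|^2+NK(\Psi)\ ,\qquad b_f=N^{-1/2}b(\chi_f)\ .
\end{equation}
The operators $b(\chi)$ commute with each other, and on $\HH_n$
\begin{equation}\label{yang}
\|b(\chi)\|\leq\sqrt n\,\|\chi\|\ ,\qquad\|[b(\chi),b(\chi')^*]\|\leq3\|\chi\|\|\chi'\|\ .
\end{equation}
The first bound \cite{Y} follows from the Schmidt decomposition of $\chi$ and Schwarz's inequality. The commutator is $\langle\chi,\chi'\rangle$ minus two one-body operators of trace norm at most $\|\chi\|\|\chi'\|$, so the second bound follows from the Pauli principle.

Call a particle {\it regular} if it is in a dimer with $|\rr|<\ell$ and $D>200\ell$, and let $n_{\rm irr}$ be the number of the other particles. By Lemma \ref{Lloc}, $\en\Psi\leq1$ implies
\begin{equation}\label{apr}
\DD(\Psi)+\langle\nu_\ell\rangle_\Psi\leq C/N\ ,\qquad\langle n_{\rm irr}\rangle_\Psi\leq C\ell^3/N\ .
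\end{equation}
For $\Psi\in\HH_{n+1}$ we single out the couple $(\x_0,\y_0)$ and freeze the rest, $\X$. Let $t_1\leq t_2\leq t_3$ be the three smallest distances from $\cc_0$ to the particles of $\X$. Set
\begin{equation}
\psi=(n+1)N^{-1/2}\Psi\ ,\qquad p(\cc_0,\X)=\int_{B_\ell}\kappa\,\al_0\,\psi\,d\rr_0\ ,
\end{equation}
where $\kappa$ belongs to the couple $(\x_0,\y_0)$. The function $p$ is our counterpart of the conditional wave function of \cite{LS}. By symmetry, an integral that is quadratic in $\psi$ and refers to this couple equals $1/N$ times the corresponding integral for $\Psi$, summed over all couples. We use this rule repeatedly. Let $A_\Psi(\x)=N^{3/2}p(N\x,\cdot)\in\HH_n$.

\begin{lem}[{\bf The Pair Amplitude}]\label{Lamp}
We have $\|A_\Psi\|_{H^1(\R^3;\HH_n)}\leq C\en\Psi$. For Schwartz functions $f$ and $h$, uniformly for $\en\Psi,\en{\Psi'}\leq1$,
\begin{equation}\label{amp}
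b_f\Psi=\int\bar fA_\Psi+o(1)\ ,\qquad\langle\Psi',\NN[h]\Psi\rangle=\int h\,\langle A_{\Psi'},A_\Psi\rangle+o(1)\ .
\end{equation}
\end{lem}

\begin{proof}
Couples with $\kappa>0$ are disjoint, so $\|p\|\leq C\|\Psi\|$. By (\ref{dys}), $\|\nabla_{\cc_0}p\|^2\leq C\DD(\Psi)/N$. This is the $H^1$ bound.

If $|\rr_0|<\ell$ and $t_1>2\ell$, then $\kappa=1$. For every $\X$ we have
\begin{equation}\label{holes}
\int_{t_1\leq25\ell}\big(|f_N|^2+N^2|\nabla f_N|^2\big)d\cc_0\leq C\ell^3N^{-2}\ .
\end{equation}
Since $\|\psi\|\leq C\sqrt N\|\Psi\|$, the first claim in (\ref{amp}) follows.

By (\ref{apr}), irregular particles contribute $o(1)$ to $\langle\Psi',\NN[h]\Psi\rangle$. The regular ones give $\int h(\cc_0/N)\overline{\psi'}\psi+o(1)$, integrated over $\{|\rr_0|<\ell,\ t_1>200\ell\}$. On this set $\psi=\al_0p+o(1)$ in $L^2$, by (\ref{one1}). Finally, $\int_{t_1\leq200\ell}|p|^2\leq\langle n_{\rm irr}\rangle_\Psi/N=o(1)$.
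\end{proof}

We now dress $b_f$ with the four-body correlations. Let $\omega=w/(\al_0\al_1)\in C^1_c(\R^9)$, and let $\omega_{ij}$ be its value on the couples $(\x_0,\y_0)$ and $(\x_i,\y_j)$. For a Schwartz function $f$ define
\begin{equation}
J=\zeta(\rr_0)\,\al_0\,\theta(t_3)\Big(1-\sum_{i,j\geq1}\omega_{ij}\Big)\ ,\qquad
B_f\Psi=\int\overline{f_N(\cc_0)}\,J\,\psi\,d\x_0d\y_0\ .
\end{equation}
Let $I_0$ be the interaction of $\x_0,\y_0$ with $\X$. Where $\theta(t_3)\neq0$, at most two particles of $\X$ are within $10\ell$ of $\cc_0$. Hence $|J|+|\nabla J|+|I_0J|\leq O(1)\al_0$, and $B_f$ and $B_f^*$ map $H^1$ into $H^1$. The function $J_1=J-\zeta\al_0$ vanishes for $t_1>11\ell$, so (\ref{holes}) gives
\begin{equation}\label{Bb}
\|B_f-b_f\|\to0\ .
\end{equation}
The commutator of $B_f$ with $K$ is the form
\begin{equation}
\Gamma_f(G,\Psi)=K(B_f^*G,\Psi)-K(G,B_f\Psi)\ ,\qquad G\in\HH_n\ ,\ \Psi\in\HH_{n+1}\ .
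\end{equation}
Fix a radial $U\in C_c^\infty(B_1)$ with $U\geq0$ and $\int U=1$. For $0<\sigma\leq1$ put $U^\sigma_\y(\x)=\sigma^{-3}U((\x-\y)/\sigma)$.

\begin{lem}[{\bf Removal of One Pair}]\label{Lmain}
Uniformly for $\en G,\en\Psi\leq1$,
\begin{multline}\label{main}
\Big|N^2\Gamma_f(G,\Psi)-\langle G,b_{-\Delta f/2}\Psi\rangle-4\pi a\int\big\langle G,\NN[U_\y^\sigma]\,b_{fU^\sigma_\y}\Psi\big\rangle d\y\Big|\\
\leq C(\eta+\sqrt\sigma)+o(1)\ ,
\end{multline}
where $C$ depends on $f$, but not on $\eta$ or $\sigma$.
\end{lem}

\begin{proof}
Let $\nabla_0=(\nabla_{\x_0},\nabla_{\y_0})$. The interactions within $\X$ cancel in $\Gamma_f$, and
\begin{multline}\label{comm}
\Gamma_f(G,\Psi)=\int\bar G\Big[\nabla_0(\bar f_NJ)\cdot\nabla_0\psi+(v(\rr_0)+\Eb)\bar f_NJ\psi\Big]\\
+\int\bar f_N\Big[I_0J\bar G\psi+\nabla_\X J\cdot\big(\bar G\nabla_\X\psi-\psi\nabla_\X\bar G\big)\Big]\ .
\end{multline}
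Insert $J=\zeta\al_0+J_1$ in the first line. By partial integration and the equation for $\al$, the part $\zeta\al_0$ contributes $N^{-2}\langle G,b_{-\Delta f/2}\Psi\rangle+O(N^{-\infty})$. Call the rest of (\ref{comm}) $\Gamma'$. Its integrand vanishes unless $|\rr_0|<\ell$ and $t_1\leq11\ell$.

{\it Step 1. Negligible terms.} Let ${\mathcal C}=\{|\rr_0|<\ell,\ t_1\leq25\ell\}$. Let $\sum'$ run over those of the three particles of $\X$ nearest to $\cc_0$ that are within distance $11\ell$, and let it be empty if $t_3\leq10\ell$. Only these particles occur in $\nabla_\X J$. We claim that
\begin{equation}\label{side}
\int_{\mathcal C}\Big(|\psi|^2+|\nabla_0\psi|^2+{\sum_p}'|\nabla_p\psi|^2\Big)\leq C\ell^3/N\ .
\end{equation}
To see this, sum over couples. A couple satisfying the conditions of ${\mathcal C}$ contains a particle counted in $M_{52\ell}$, so there are at most $CNM_{52\ell}$ of them. At most $CN$ couples have $|\rr|<\ell$ and $t_3>10\ell$, so every particle occurs in at most $CN$ gradient terms. By (\ref{gradp}), the left side of (\ref{side}) is at most $C(\DD(\Psi)+\langle M_{52\ell}\rangle_\Psi)$, which proves the claim.

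The integrand of $\Gamma'$ is linear in the functions appearing in (\ref{side}). A change of their coefficients that is supported in ${\mathcal C}$ and has squared $L^2$ norm $O(\ell^6N^{-4})$ therefore changes $\Gamma'$ by $O(\ell^{9/2}N^{-5/2})=o(N^{-2})$. We call such a change {\it negligible}. By (\ref{holes}), the term with $\nabla f_N$ is negligible. So is the region where an irregular particle of the configuration $\X$ lies within $25\ell$ of $\cc_0$. Indeed, integrating over that region and using (\ref{gradp}) and (\ref{apr}),
\begin{equation}\label{irr}
\int|f_N|^2\al_0^2\Big(|G|^2+{\sum_p}'|\nabla_pG|^2\Big)\leq\frac{C\ell^3}{N^3}\big(\langle n_{\rm irr}\rangle_G+\DD(G)\big)\leq\frac{C\ell^6}{N^4}\ .
\end{equation}

{\it Step 2. Reduction to four particles.} Write $\X=(\x_1,\y_1,\X')$, and let
\[
\XX_{11}=\{\xi\in\XX_0,\ {\rm dist}(\z,\X')>100\ell\}\ .
\]
Define $\XX_{ij}$ likewise with the couple $(\x_i,\y_j)$. These $n^2$ sets are disjoint subsets of ${\mathcal C}$. They contain all configurations in which $|\rr_0|<\ell$ and a regular particle of $\X$ lies within $21\ell$ of $\cc_0$. By Step 1 and symmetry, we may replace $\Gamma'$ by $n^2$ times the integral over $\XX_{11}$. There $J_1=-w/\al_1$ and $I_0=I$.

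Let $g(\cc_1,\X')\al_1$ be the projection of $G$ onto $\al_1$ in $L^2(B_\ell,d\rr_1)$, and let $\nabla_1=(\nabla_{\x_1},\nabla_{\y_1})$. If $|\rr_1|<\ell$ and ${\rm dist}(\cc_1,\X')>89\ell$, then $(\x_1,\y_1)$ is a dimer of $\X$. With all integrals restricted in this way, (\ref{one1}) and (\ref{apr}) give
\begin{gather}
n^2\int|g|^2\leq CN\ ,\qquad n^2\int|\nabla_{\cc_1}g|^2\leq C/N\ ,\label{g}\\
n^2\int\big(|G-g\al_1|^2+|\nabla_1G-g\nabla_1\al_1|^2\big)\leq C/N\ .
\end{gather}
On $\XX_{11}$ the points $\cc_0$ and $\cc_1$ are within $11\ell$ of $\z$. Hence the replacements
\begin{equation}\label{repl}
f_N(\cc_0)\to f_N(\z)\ ,\qquad G\to g(\z,\X')\al_1\ ,\qquad\nabla_1G\to g(\z,\X')\nabla_1\al_1
\end{equation}
cause errors whose squared norm, summed over the $\XX_{ij}$, is $O(\ell^5N^{-4})$. They are negligible, and so is the replacement of $\zeta$ by $1$.

The integrand is now $\overline{f_N(\z)g(\z,\X')}$ times
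\[
\al_1\nabla_0J_1\cdot\nabla_0\psi+(v(\rr_0)+\Eb+I)\al_1J_1\psi+I\al_0\al_1\psi+\nabla_1J_1\cdot(\al_1\nabla_1\psi-\psi\nabla_1\al_1)\ .
\]
We add $\nabla_1\al_1\cdot\nabla_1(J_1\psi)+(v(\rr_1)+\Eb)\al_1J_1\psi$, whose $\rr_1$-integral vanishes. Since $\al_1J_1=-w$ does not depend on $\z$, the $\xi$-integral of the sum is $\int_{\XX_0}(I\al_0\al_1-\kk w)\psi$. Thus
\begin{equation}\label{step2}
\Gamma'=n^2\int_{{\rm dist}(\z,\X')>100\ell}\overline{f_Ng}\,\Big(\int_{\XX_0}Y\psi\,d\xi\Big)d\z\,d\X'+o(N^{-2})\ .
\end{equation}

{\it Step 3. The scattering length.} We apply Lemma \ref{Lcoll} to $h=\psi(\z,\cdot,\X')$. Call two particles of each spin an isolated cluster if $|\xi|\leq25\ell$ and all others are farther than $100\ell$ from their center $\z$. Isolated clusters are disjoint, and their particles are counted in $M_{72\ell}$. Their division into dimers and loose particles is the same with or without the other particles. Freezing $\z$ subtracts $\frac14\nabla_\z$ from each particle gradient, and $|\nabla_\z\psi|^2\leq C\sum_p\ee_p(\psi)$, summed over the cluster. Hence $\ee(h)\leq C\sum_p\ee_p(\psi)$. There are $\binom{n+1}2^2$ ways to choose the four particles, so
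\begin{equation}
\int_{{\rm dist}(\z,\X')>100\ell} Q(h)\leq\frac C{N^3}\Big(\DD(\Psi)+\langle\ell^{-3}M_{72\ell}+\nu_\ell\rangle_\Psi\Big)\leq\frac C{N^4}\ .
\end{equation}
Also $\int|f_Ng|^2\leq CN^{-4}$, by (\ref{g}). Replacing the inner integral in (\ref{step2}) by $4\pi a\,m(h)$ therefore costs at most $(C\eta+o(1))N^{-2}$.

We now undo the first two replacements in (\ref{repl}), restore the sum over the sets $\XX_{ij}$, and drop the terms in which $\x_i$ is irregular in $\X$. All of this is negligible, as before. In the remaining terms $t_1\geq19\ell$, so that $\kappa=1$. We arrive at
\begin{equation}\label{step3}
\Big|\Gamma'-4\pi a\int\bar G\,\bar f_N\,p\sum_{i\ {\rm regular}}U_0(\cc_0-\x_i)\,d\cc_0\,d\X\Big|\leq\frac{C\eta+o(1)}{N^2}\ .
\end{equation}

{\it Step 4. Smoothing.} Let $U_1(\cc)=N^{-3}(U^\sigma_{\bf 0}*U^\sigma_{\bf 0})(\cc/N)$. The charge distribution $U_0-U_1$ is radial and neutral. By Newton's theorem, the Coulomb interaction of two copies at distance $d$ is bounded in modulus by $C\min\{1/\ell,1/d\}$, and vanishes for $d>4\sigma N$. Hence
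\begin{equation}\label{coul}
\Big\|\sum_{i\ {\rm regular}}(U_0-U_1)(\cdot-\x_i)\Big\|^2_{\dot H^{-1}}\leq\frac{CN}\ell+C\sigma N\sum_{i\neq k\ {\rm regular}}|\x_i-\x_k|^{-2}\ .
\end{equation}
In the last sum $|\x_i-\x_k|\geq\half|\cc-\x_k|$, where $\cc$ is the center of the dimer of $\x_i$. Hardy's inequality for $\kappa G$ in the variable $\cc$, together with (\ref{dys}), bounds the expectation of this sum in $G$ by $CN\DD(G)\leq C$. By Lemma \ref{Lamp}, $\|\nabla_{\cc_0}(\bar f_Np)\|\leq CN^{-5/2}$. Replacing $U_0$ by $U_1$ in (\ref{step3}) thus costs at most $C(\ell^{-1}+\sigma)^{1/2}N^{-2}$.

Since $U_1=O(N^{-3})$, the irregular $\x_i$ can be put back at a cost $o(N^{-2})$, by (\ref{apr}). Finally,
\[
N^2\sum_iU_1(N\x-\x_i)=\int U^\sigma_\y(\x)\,\NN[U^\sigma_\y]\,d\y\ .
\]
The first relation in (\ref{amp}) and dominated convergence in $\y$ now give (\ref{main}).
\end{proof}

In particular, for large $N$,
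\begin{equation}\label{crude}
|\Gamma_f(G,\Psi)|\leq CN^{-2}\en G\en\Psi\ .
\end{equation}

The limit $N\to\infty$ is described by a measure, as in the work of Ammari and Nier on Bosons \cite{AN}. Let $\Psi\in\HH_N$ be unit vectors and $\chi_1,\chi_2,\dots$ orthonormal pair functions, all depending on $N$. Along a subsequence, the expectations of all polynomials in the operators $N^{-1/2}b(\chi_m)$ and their adjoints converge. By (\ref{yang}), the limit is a positive functional on polynomials in {\it commuting} variables $u_m,\bar u_m$, and multiplication by $u_m$ is a contraction in the associated inner product. By the spectral theorem the functional is given by a probability measure $\mu$. For each finitely supported unit vector $(s_m)$, all even moments of $|\sum\bar s_mu_m|$ are at most $1$, again by (\ref{yang}). Therefore
\begin{equation}\label{bessel}
\sum_m|u_m|^2\leq1\qquad\mu\text{-almost everywhere.}
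\end{equation}

Unless stated otherwise we take $\chi_m=\chi_{e_m}$, for an orthonormal basis $e_m$ of $L^2(\R^3)$ made of Schwartz functions. Then $\mu$ is a measure on the unit ball of $L^2(\R^3)$, and $b_f$ corresponds to $\langle f,u\rangle$ for every $f\in L^2$. A {\it monomial} $\PP$ is a product of operators $b_f$ and $b_f^*$, and $\PP(u)$ is the corresponding function. We abbreviate ${\mathcal V}(u)=-\half\Delta u+4\pi a|u|^2u$.

\begin{lem}[{\bf Classical Limit}]\label{Lcl}
{\rm (a)} $\|[b_f,\vartheta(NK)]\|\to0$ for $f\in L^2$ and $\vartheta\in C_c([0,\infty))$.

{\rm (b)} If $\Psi=\one(NK\leq\Lambda)\Psi$, then $\|u\|_{H^1}^2\leq C(1+\Lambda)$ for $\mu$-almost all $u$.

{\rm (c)} In the situation of {\rm (b)}, let $G=\PP'\Psi+o(1)$ and $G'=\PP\Psi+o(1)$ in norm, with monomials $\PP,\PP'$ and with $\en G,\en{G'}\leq C$. Then, for Schwartz $f$,
\begin{equation}\label{lim}
\limsup_{N\to\infty}\Big|N^2\Gamma_f(G,G')-\int\overline{\PP'(u)}\,\PP(u)\,\langle f,{\mathcal V}(u)\rangle\,d\mu\Big|\leq C\eta\ .
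\end{equation}
\end{lem}

\begin{proof}
By (\ref{crude}), $\|[B_f,(1+NK)^{-1}]\|\leq C/N$. Part (a) follows from (\ref{Bb}), the Stone-Weierstrass theorem and the density of Schwartz functions.

Let $\Pi=\one(NK\leq\Lambda+1)$. By (a), $\PP\Psi=\Pi\PP\Psi+o(1)$ for every monomial. Let $f_1,\dots,f_M$ be Schwartz functions that are orthonormal in $H^{-1}$. Lemma \ref{Lamp}, applied to $\Pi\PP\Psi$, and Bessel's inequality give
\[
\sum_m\|b_{f_m}\PP\Psi\|^2\leq C(1+\Lambda)\|\PP\Psi\|^2+o(1)\ .
\]
By iteration, $\int(\sum_m|\langle f_m,u\rangle|^2)^kd\mu\leq C^k(1+\Lambda)^k$ for all $k$. This proves (b).

For $h\in C_c^\infty$, multiplication by $h$ is compact from $H^1$ to $H^{-1}$. It can thus be approximated in that norm by finite sums $\sum|f_m\rangle\langle f'_m|$ with Schwartz functions. By (\ref{amp}), $\Pi\,\NN[h]\,\Pi$ is approximated to the same accuracy, up to a constant factor and $o(1)$, by $\Pi\sum b_{f_m}^*b_{f'_m}\Pi$. In view of (b), $\NN[h]$ may therefore be replaced by $\int h|u|^2$ in the limit of a matrix element between monomials applied to $\Psi$. So the two terms subtracted in (\ref{main}) converge to the integral in (\ref{lim}), with $U^\sigma_{\bf 0}*U^\sigma_{\bf 0}*|u|^2$ in place of $|u|^2$. Letting $\sigma\to0$, with (b) and dominated convergence, we obtain (c).
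\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Replacing $H$ by $K$ changes only a phase. As in \cite{ESY2}, we first cut off the energy. Since $0\leq b_{\phi_0}^*b_{\phi_0}\leq1$ on $\HH_N$, the second hypothesis in (\ref{hyp}) says that $(1-b_{\phi_0}^*b_{\phi_0})\Psi\to0$. Let $\vartheta$ be continuous, with values in $[0,1]$, equal to $1$ on $[0,\Lambda/2]$ and to $0$ beyond $\Lambda$. By Lemma \ref{Lcl}(a), the normalized vector $\vartheta(NK)\Psi$ again satisfies (\ref{hyp}). It is within $C\Lambda^{-1/2}$ of $\Psi$, and this distance is conserved in time. Both $\gamma/N$ and the expectation of $\NN[h]$ are Lipschitz functions of the unit vector, uniformly in $N$. We may therefore assume $\Psi=\one(NK\leq\Lambda)\Psi$.

Let $\PP$ be a monomial with Schwartz test functions and equally many factors $b$ and $b^*$; all other monomials have expectation zero. Let $\widetilde\PP$ arise from $\PP$ by replacing each $b_f$ by $\Pi B_f\Pi$. By (\ref{Bb}) and Lemma \ref{Lcl}(a), the expectations of $\PP$ and $\widetilde\PP$ in $\Psi_t$ differ by $o(1)$, uniformly in $t$. We have
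\[
\frac d{dt}\langle\Psi_t,\widetilde\PP\Psi_t\rangle=-iN^2\langle\Psi_t,[\widetilde\PP,K]\Psi_t\rangle\ .
\]
By the Leibniz rule this is a sum of terms $-iN^2\Gamma_f(G,G')$ and complex conjugates of such terms, with $G,G'$ as in Lemma \ref{Lcl}(c). By (\ref{crude}) the derivative is bounded. The Arzel\`a-Ascoli theorem thus shows that any subsequence has a further subsequence along which $\Psi_t$ has a limit measure $\mu_t$ for all $t$, with moments continuous in $t$.

We integrate in time and apply (\ref{lim}). Since $\mu_t$ does not depend on $\eta$, we can then let $\eta\to0$, and obtain
\begin{equation}\label{liou}
\int\PP\,d\mu_t-\int\PP\,d\mu_0=\int_0^t\!ds\int\frac d{d\eps}\PP\big(u-i\eps{\mathcal V}(u)\big)\Big|_{\eps=0}d\mu_s(u)\ .
\end{equation}
This is the differential form of (\ref{hier}), tested between products of Schwartz functions. By Lemma \ref{Lcl}(b) and Sobolev's inequality, $|u|^2u$ is bounded in $L^2$ on the support of $\mu_s$. The interaction term is therefore bounded in trace norm, and freely evolving test functions turn (\ref{liou}) into (\ref{hier}).

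At $t=0$ we have $\int|\langle\phi_0,u\rangle|^2d\mu_0=1$ and $\|u\|\leq1$. Hence $\mu_0$ is carried by the multiples of $\phi_0$ of norm one. By Theorem \ref{T3}, $\mu_t$ is carried by those of $\phi_t$. As the subsequence was arbitrary, $\|b_{\phi_t}\Psi_t\|\to1$. The statement about $\NN[h]$ follows from the last paragraph of the proof of Lemma \ref{Lcl}.

Finally, apply (\ref{bessel}) to $\Psi_t$, with $\chi_1=\chi_{\phi_t}$ and any sequence of unit vectors $\chi_2\perp\chi_1$. Since $|u_1|=1$ almost everywhere, $\langle\chi_2,\gamma_t\chi_2\rangle/N\to0$. As $\gamma_t\geq0$, this proves (\ref{concl}).
\end{proof}

For Theorem \ref{T2}, let $E_{n_\uparrow,n_\downarrow}(L)$ be the ground state energy of $K$ in a Dirichlet cube of side $L$, and let $E_n=E_{n,n}$.

\begin{lem}[{\bf Energy in a Small Box}]\label{Lbox}
For each fixed $\lambda$, uniformly for $n\leq\lambda L$ as $L\to\infty$,
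\begin{equation}
E_n(L)\geq2\pi a\,n^2/L^3-o(1/L)\ .
\end{equation}
\end{lem}

\begin{proof}
We claim that if $N\to\infty$ and $L/N\to s\in(0,\infty)$, then
\begin{equation}\label{chem}
\liminf N^2\big(E_N(L)-E_{N-1}(L)\big)\geq4\pi a/s^3\ .
\end{equation}
By compactness it follows that $E_n-E_{n-1}\geq(4\pi a-o(1))n/L^3$ uniformly for $\delta L\leq n\leq\lambda L$. The Lemma is then obtained by summing over $n$, using $E_n\geq0$ for $n\leq\delta L$, and letting $\delta\to0$.

Let $\Psi$ be a ground state for $E_N(L)$. By Lemma \ref{Ltrial}, $NE_N(L)\leq C$. Pass to a subsequence along which the left side of (\ref{chem}) is a limit $\beta$ and $\Psi$ has a limit measure $\mu$. Let ${\mathcal O}$ be the open cube of side $s$, all cubes being centered at the origin. For $f\in C_c^\infty({\mathcal O})$ and large $N$, the operators $B_f$ and $B_f^*$ preserve the Dirichlet form domains. For $f\in C_c^\infty(\R^3\setminus\overline{\mathcal O})$, the operator $b_f$ eventually vanishes on functions supported in the box. These two classes span a dense subspace of $L^2$. The proof of Lemma \ref{Lcl} therefore applies with the Dirichlet operator in place of $K$, for monomials without factors $b^*$. It shows that $\mu$ is carried by a bounded subset of $H^1_0({\mathcal O})$. Taking $h=1$ near $\overline{\mathcal O}$ in $\NN[h]$, we also see that $\|u\|=1$ almost everywhere.

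For $f\in C_c^\infty({\mathcal O})$ the eigenvalue equation and the variational principle give
\begin{equation}
\Gamma_f(B_f\Psi,\Psi)=E_N\|B_f\Psi\|^2-K(B_f\Psi)\leq(E_N-E_{N-1})\|B_f\Psi\|^2\ .
\end{equation}
The equality and (\ref{crude}) show that $\en{B_f\Psi}\leq C$, so (\ref{lim}) applies. It excludes $\beta=-\infty$, and we may assume $\beta<\infty$. Letting $\eta\to0$, we obtain
\[
\beta\int|\langle f,u\rangle|^2d\mu\geq{\rm Re}\int\overline{\langle f,u\rangle}\langle f,{\mathcal V}(u)\rangle\,d\mu\ .
\]
This extends to $f\in H^1_0({\mathcal O})$. Summing over the Dirichlet eigenfunctions of ${\mathcal O}$, we find $\beta\geq4\pi a\int\|u\|_4^4\,d\mu\geq4\pi a/s^3$.
\end{proof}

The last task is to cut a large box into small ones. Ordinary bracketing would break the pairs that straddle a wall, at a cost far larger than the energy we want to compute. We use localization by labels (cf.\ \cite{L}), arranged so that the members of a dimer receive the same label.

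\begin{proof}[Proof of Theorem \ref{T2}]
{\it Upper bound.} Choose a normalized $\phi\in C_c^\infty((0,1)^3)$ with $\int|\phi|^4\leq1+\eps$, and apply Lemma \ref{Ltrial} to $s^{-3/2}\phi(\cdot/s)$. This puts $N$ pairs in a cube of side $sN$, far from its walls. Their density is $\rho'=s^{-3}N^{-2}$, and the value of $K$ per pair is at most
\[
\rho'\Big(s\int|\nabla\phi|^2+(2\pi a+\eta^2)(1+\eps)+o(1)\Big)\ .
\]
Take $N=\lfloor(s^3\rho)^{-1/2}\rfloor-1$, so that $\rho<\rho'=\rho(1+o(1))$. Place copies of this state in as many disjoint cubes as are needed, and antisymmetrize. The copies do not interact, and the fewer than $N$ pairs left over do not affect the thermodynamic limit. Now let $\rho\to0$, then $s\to0$, and then $\eps,\eta\to0$.

{\it Lower bound.} Fix a small $\eps$ and a large $M$, and let $L=(M/\rho)^{1/2}$ and $d=\eps L$. Take a grid of cubes of side $L$, indexed by $k\in{\mathbb Z}^3$. Choose $j_k\geq0$ with $\sum j_k^2=1$ and $\sum|\nabla j_k|^2\leq Cd^{-2}$, where $j_k$ is supported in the concentric cube of side $L+2d$. Let $\Sigma$ be the set of points within $3d$ of the walls of the grid. We shall average over translations of the grid; a given point then lies in $\Sigma$ with probability at most $C\eps$.

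Let ${\bf j}(\x)=\sum_kj_k(\x)\delta_k$, a unit vector in $\ell^2({\mathbb Z}^3)$. For each couple put $\kappa'=\min\{\kappa,(d-|\rr|)_+\}$. The couples with $\kappa'>0$ are disjoint. To each of them we assign the normalization of
\begin{equation}\label{label}
(1-\kappa')\,{\bf j}(\x_i)\otimes{\bf j}(\y_j)+\kappa'\sum_kj_k(\cc)\,\delta_k\otimes\delta_k\ .
\end{equation}
This is a convex combination of two nonnegative unit vectors, so its norm is at least $2^{-1/2}$. To every other particle we assign ${\bf j}$ at its position. The tensor product ${\bf J}$ of all these vectors is a real unit vector. It is a Lipschitz function of the configuration, and is covariant under permutations of particles of equal spin. Its components ${\bf J}_{\bf k}$ are indexed by the ways ${\bf k}$ of giving each particle a label in ${\mathbb Z}^3$.

For a unit vector $\Psi\in\HH_n$ in the large box, the IMS formula reads
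\[
\sum_{\bf k}K({\bf J}_{\bf k}\Psi)=K(\Psi)+\langle|\nabla{\bf J}|^2\rangle_\Psi\ .
\]
Here $|\nabla{\bf J}|^2$ is the sum of the squared gradients of the factors, since these are real unit vectors. The gradient of $\kappa'$ is bounded, and it vanishes unless the couple consists of particles counted in $\nu_{d-1}$. The two vectors in (\ref{label}) coincide unless $\x_i\in\Sigma$. By (\ref{tail}), the average of $\langle|\nabla{\bf J}|^2\rangle_\Psi$ over the grids is therefore at most $Cnd^{-2}+C\eps K(\Psi)$.

Next we drop the interactions between particles with different labels. Two such interacting particles lie in $\Sigma$. They do not form a dimer, because then $\kappa'=1$. By the counting argument in the proof of Lemma \ref{Lloc}, the average error is at most $C\eps\langle P_s\rangle_\Psi$ for a fixed $s$, which is at most $C\eps K(\Psi)$ by (S). In ${\bf J}_{\bf k}\Psi$ the particles with a given label obey Fermi statistics and are confined to a cube of side $L'=(1+4\eps)L$. Hence
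\begin{equation}\label{cut}
(1+C\eps)K(\Psi)+\frac{C\rho n}{\eps^2M}\geq\min\sum_kE_{n_{k\uparrow},n_{k\downarrow}}(L')\ ,
\end{equation}
where the minimum is over all distributions of the particles among the cubes. The number of cubes is asymptotically the volume divided by $L^3$.

We claim that, as $\rho\to0$, uniformly in the particle numbers,
\begin{equation}\label{gc}
E_{n_\uparrow,n_\downarrow}(L')\geq2\pi a\rho(n_\uparrow+n_\downarrow)-2\pi a\rho^2L'^3(1+o(1))\ .
\end{equation}
Assume $n_\uparrow\geq n_\downarrow$, and note that $\rho L^3=ML$ and $\rho^2L^3=M^2/L$. Let $C_2$ be a large constant. There are three cases.

If $n_\uparrow\geq C_2\rho L^3$, at least half of the particles of spin up have a neighbor of equal spin within distance $\max\{1,CLn_\uparrow^{-1/3}\}$, by the pigeonhole principle. Lemma \ref{Lloc} then bounds the energy from below by $cn_\uparrow\min\{1,n_\uparrow/L^3\}$. This exceeds $4\pi a\rho n_\uparrow$ if $C_2$ is large and $\rho$ is small.

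If $n_\downarrow<n_\uparrow<C_2\rho L^3$, every configuration has a loose particle. The energy is then at least a positive constant, whereas the right side of (\ref{gc}) tends to zero.

If $n_\downarrow=n_\uparrow<C_2\rho L^3$, Lemma \ref{Lbox} applies, and $n_\uparrow^2/L'^3\geq2\rho n_\uparrow-\rho^2L'^3$. This proves (\ref{gc}).

We insert (\ref{gc}) into (\ref{cut}), divide by the volume and take the thermodynamic limit. The result is
\begin{equation}
(1+C\eps)\liminf_{\rho\to0}\frac{e(\rho)+\Eb\rho}{\rho^2}\geq4\pi a-2\pi a(1+4\eps)^3-\frac C{\eps^2M}\ .
\end{equation}
Letting $M\to\infty$ and then $\eps\to0$ completes the proof.
\end{proof}

We close with the limits of these results. The proofs use compactness and give no rate of convergence. Theorem \ref{T2} concerns the energy only, and makes no claim about condensation in the thermodynamic limit. The potentials are fixed as $N\to\infty$ or $\rho\to0$, so the pairs are small compared with their spacing; the crossover to overlapping Cooper pairs is outside the reach of the method. Finally, in the examples of Proposition \ref{P1} it is the repulsion between equal spins that prevents larger clusters. The theorems apply equally if (S) holds for another reason, such as the Pauli principle, but we have not verified (S) in such a case.

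\end{document}
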